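\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quasiconformal unknotting of planes]{Quasiconformal unknotting of planes\\ in codimension two and higher}
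\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C65. Secondary 30L10, 57N35, 57N45.}
\keywords{quasiplanes, quasilines, quasisymmetric maps, extension theorems, unknotting, uniform domains of higher order}

\begin{abstract}
We determine which quasisymmetric embeddings $f:\RR^n\to\RR^N$, with $n\le N-2$ and $N\neq4$, extend to quasiconformal maps of $\RR^N$. The answer is a scale-invariant filling condition on the complement of $f(\RR^n)$. It concerns only loops, except in codimension two with $N\geq5$, where it concerns spheres of every dimension. No smallness or rectifiability is assumed. As a special case we obtain an analogue, for curves in space, of Ahlfors' characterization of quasicircles. The main step shows that an equicontinuous family of topological flattenings, one for each location and scale, can be replaced by a single quasiconformal flattening.
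\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

The images of a line under quasiconformal maps of the plane are completely understood:
\begin{itemize}
\item a properly embedded line in $\RR^2$ is such an image if and only if it has \emph{bounded turning}, meaning that the diameter of each subarc is at most a fixed multiple of the distance between its endpoints \cite{Ahlfors};
\item every quasisymmetric embedding $\RR\to\RR^2$ extends to a quasiconformal map of $\RR^2$ \cite{Tukia}.
\end{itemize}
Both statements fail in $\RR^3$, where a curve of bounded turning can be knotted or wild. This paper finds what replaces them in codimension at least two.

A \emph{quasiplane} is the image of $\RR^n=\RR^n\times\{0\}$ under a quasiconformal homeomorphism of $\RR^N$, and a \emph{quasiline} is a quasiplane with $n=1$. Azzam, Badger and Toro \cite{ABT} studied the rectifiability of quasiplanes of arbitrary codimension, by means of extension theorems for maps that are almost affine at all locations and scales; see also \cite{DVe}. Behind their work lie two more basic questions. Which sets are quasiplanes, and which embeddings of $\RR^n$ extend quasiconformally? The classical sufficient condition is perturbative.

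\begin{theorem}[\cite{TV84}]\label{t:small}
Suppose $1\le n\le N-1$. There is $s=s(N)>0$ such that an $\eta$-quasisymmetric embedding $f:\RR^n\to\RR^N$ extends to a quasiconformal map of $\RR^N$ whenever $\eta(t)\le t+s$ for $t\le 1/s$.
\end{theorem}

In another direction, Gauld and V\"ais\"al\"a \cite{GV} passed from local to global quasiconformal flatness. Their theorem presupposes quasiconformal flattenings near each point, and it excludes codimension two. Necessary conditions are provided by the uniform domains of higher order of Alestalo \cite{Alestalo} and Heinonen and Yang \cite{HY}. We use Alestalo's definition, altered so as to ignore loops that link the set. The image of a map $\gamma$ is written $|\gamma|$.

\begin{definition}\label{d:uniform}
Let $\Sigma\subset\RR^N$ be closed and let $U=\RR^N\setminus\Sigma$. A map $\gamma:S^k\to U$ is \emph{admissible} if $k\ge2$, or if $k=1$ and $\gamma$ is null-homologous in $U$. We call $U$ \emph{$(k,c)$-uniform} if every admissible $\gamma:S^k\to U$ has an extension $\bar\gamma:B^{k+1}\to U$ with
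\begin{equation}\label{e:uniform}
\diam|\bar\gamma|\le c\diam|\gamma|\quad\text{and}\quad \dist(p,|\gamma|)\le c\dist(p,\Sigma)\ \text{ for all }p\in|\bar\gamma|.
\end{equation}
\end{definition}

Our first main result is that these necessary conditions are sufficient.

\begin{theorem}\label{t:main}
Suppose $1\le n\le N-2$ and $N\neq4$. An $\eta$-quasisymmetric embedding $f:\RR^n\to\RR^N$ extends to a quasiconformal homeomorphism of $\RR^N$ if and only if, for some $c$, the set $\RR^N\setminus f(\RR^n)$ is
\begin{enumerate}
\item $(1,c)$-uniform, in the case that $N=3$ or $N-n\ge3$;
\item $(k,c)$-uniform for all $k\ge1$, in the case that $N\ge5$ and $N-n=2$.
\end{enumerate}
The dilatation of the extension is then bounded in terms of $N$, $\eta$ and $c$. If $f$ is bi-Lipschitz, the extension can be taken bi-Lipschitz.
\end{theorem}

For curves, this gives a description in which no parameterization appears.

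\begin{corollary}\label{c:curves}
Suppose $N=3$ or $N\ge5$. A properly embedded line in $\RR^N$ is a quasiline if and only if it has bounded turning and its complement is $(1,c)$-uniform for some $c$.
\end{corollary}

One additional dimension removes every obstruction, however wild the embedding may be. Knots show that the additional dimension is needed.

\begin{corollary}\label{c:stable}
Suppose $1\le n\le N-2$ and $N\ge4$. Every $\eta$-quasisymmetric embedding $\RR^n\to\RR^N$ extends to a $K(N,\eta)$-quasiconformal homeomorphism of $\RR^{N+1}$.
\end{corollary}

The second main result, on which the first rests, reduces the extension problem to topology. Given $f$ and $z=(a,r)\in\HH:=\RR^n\times(0,\infty)$, put
\[
\rho(z)=\max_{|x-a|\le r}|f(x)-f(a)|,\qquad f_z(x)=\frac{f(a+rx)-f(a)}{\rho(z)}.
\]
A set of embeddings $\RR^n\to\RR^N$ is \emph{uniformly flat} if there is a compact set $\cK$ of homeomorphisms of $\RR^N$ such that each of the embeddings is the restriction of a member of $\cK$.

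\begin{theorem}\label{t:flat}
Suppose $1\le n\le N-2$ and $N\ne4$. An $\eta$-quasisymmetric embedding $f:\RR^n\to\RR^N$ has a quasiconformal extension to $\RR^N$ if and only if $\{f_z:z\in\HH\}$ is uniformly flat. In that case there is a quasiconformal extension $F$ with
\begin{equation}\label{e:deriv}
C^{-1}\frac{\rho(x,|y|)}{|y|}|v|\le |DF(x,y)v|\le C\frac{\rho(x,|y|)}{|y|}|v|\qquad(v\in\RR^N)
\end{equation}
for almost every $(x,y)\in\RR^n\times\RR^{N-n}$, where $C$ depends only on $N$, $\eta$ and $\cK$.
\end{theorem}

For limit sets of Kleinian groups the uniformity is automatic.

\begin{corollary}\label{c:klein}
Suppose $1\le n\le N-2$ and $N\neq4$. Let $\Lambda$ be the limit set of a convex cocompact group of M\"obius transformations of $S^N$, and assume that $\Lambda$ is a quasisymmetric image of $S^n$. If a homeomorphism of $S^N$ takes $\Lambda$ to a round sphere, then a quasiconformal homeomorphism does so too.
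\end{corollary}

Theorem \ref{t:main} is a quasiconformal counterpart of the topological theorems of Stallings \cite{Stallings}, Bryant and Seebeck \cite{BS}, Chapman \cite{Chapman}, and Boyd and Wright \cite{BW}. These flatten each $f_z$ separately. Two difficulties remain. The first is to choose the flattenings equicontinuously. In codimension two this requires an argument, because a small perturbation of an unknotted sphere may contain a small knot; we use Quinn's controlled $h$-cobordism theorem \cite{Quinn}.

The second difficulty is that flattenings chosen at different locations and scales twist relative to one another, and the twisting may accumulate. We record it by finitely valued cocycles on the hyperbolic space $\HH$. Hyperbolicity gives these cocycles finitely valued primitives, which tell us how to untwist. The vanishing of $\ell^\infty$-cohomology used here is a known phenomenon \cite{Mineyev}, as is its relevance to topology with bounded geometry \cite{ABW}. The untwisted flattenings are patched together using the Edwards--Kirby deformation theorem \cite{EK} and Gromov's theory of flexible sheaves \cite{Gromov}. Finally, Sullivan's approximation theory, in the form given by Tukia and V\"ais\"al\"a \cite{TV81}, makes the result quasiconformal. That theory is not available in dimension four, and we do not know whether Theorems \ref{t:main} and \ref{t:flat} hold there. Our constants come from compactness and are not explicit.

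The paper is arranged as follows. Sections \ref{s:pre1} and \ref{s:pre2} state the results that we quote. Section \ref{s:outline} formulates four propositions and deduces the theorems and corollaries from them. The propositions are proved in \S\S\ref{s:close}--\ref{s:scales}.

Throughout, $q=N-n\ge2$ and $N\ne4$, except where Corollary \ref{c:stable} is concerned. Points of $\RR^N$ are written $(x,y)\in\RR^n\times\RR^q$, and $B(p,r)$ is a closed ball. We identify $\RR^n\cup\{\infty\}\subset\RR^N\cup\{\infty\}$ with $S^n\subset S^N$, which carry the chordal metric.

\section{Preliminaries I: quasisymmetric and solid maps}\label{s:pre1}

An embedding $f$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if $|x-a|\le t|x'-a|$ implies $|f(x)-f(a)|\le\eta(t)|f(x')-f(a)|$. A homeomorphism of $\RR^N$ is quasiconformal if and only if it is quasisymmetric; see \cite[Chapters 10--11]{Heinonen} for this and the other basic facts used below. An $\eta$-quasisymmetric $f:\RR^n\to\RR^N$ satisfies
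\begin{equation}\label{e:rho}
\rho(a,r)\le\eta\left(\frac{r}{|x-a|}\right)|f(x)-f(a)|\quad\text{for all }x\ne a.
\end{equation}
It extends to an embedding $S^n\to S^N$ fixing $\infty$. We write $\Sigma_f=f(S^n)$ and $U_f=S^N\setminus\Sigma_f$. Call $f$ \emph{normalized} if $f(0)=0$ and $\rho(0,1)=1$. The normalized $\eta$-quasisymmetric embeddings form a compact set under uniform convergence on $S^n$.

For $z=(a,r)\in\HH$, define similarities of $\RR^N$ by
\[
\sigma_z(p)=a+rp,\qquad \tau_z(p)=f(a)+\rho(z)p.
\]
We also let $\sigma_z$ act on $\HH$ by $\sigma_z(a',r')=(a+ra',rr')$. If $F$ extends $f$, or a restriction of $f$, we put $F_z=\tau_z^{-1}F\sigma_z$. By quasisymmetry,
\begin{equation}\label{e:basepoint}
\tau_z^{-1}\tau_w\text{ stays in a compact set of similarities whenever }\sigma_z^{-1}\sigma_w\text{ does.}
\end{equation}

Let $\cH$ be the group of homeomorphisms of $\RR^N$, with the topology of uniform convergence on $S^N$. It is a completely metrizable topological group. Let $G\subset\cH$ consist of the maps that are the identity on $\RR^n$, and let $G_0\subset G$ consist of those that preserve orientation. For compact $D\subset\RR^N$, let $\Emb(D)$ be the space of embeddings $D\to\RR^N$ with the uniform topology. The members of a relatively compact subset of $\Emb(D)$ are equicontinuous, and so are their inverses. By invariance of domain, they map any given ball in $D$ onto sets containing a ball of fixed radius about the image of its center.

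The \emph{quasihyperbolic metric} of a domain $U\subsetneq\RR^N$ has length element $|dp|/\dist(p,\partial U)$. A homeomorphism between two such domains is \emph{solid} if it and its inverse are uniformly continuous in these metrics.

\begin{theorem}[{\cite[\S7]{TV81}}]\label{t:solid}
If $N\neq4$, every solid homeomorphism between proper subdomains of $\RR^N$ is within quasihyperbolic distance $1$ of a homeomorphism that is $L$-bi-Lipschitz in the quasihyperbolic metrics. The constant $L$ depends only on $N$ and the two moduli of continuity.
\end{theorem}

\section{Preliminaries II: results from geometric topology}\label{s:pre2}

An embedding $f:S^n\to S^N$ is \emph{flat} if it extends to a homeomorphism of $S^N$. Since homeomorphisms of $S^n$ extend to $S^N$ by taking joins, this depends only on $\Sigma_f$. We call $f$ \emph{locally $k$-unknotted} if for each $\eps>0$ there is $\delta>0$ such that every admissible map $S^k\to U_f$ of chordal diameter less than $\delta$ has an extension $B^{k+1}\to U_f$ of chordal diameter less than $\eps$. If $q\ge3$, all loops are admissible by Alexander duality, and local $1$-unknottedness is the usual 1-LCC condition.

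\begin{theorem}\label{t:topflat}
An embedding $f:S^n\to S^N$ is flat in each of the following cases.
\begin{enumerate}
\item $N\ge5$, $q\ge3$, and $f$ is locally $1$-unknotted.
\item $N\ge5$, $q=2$, $f$ is locally $k$-unknotted for all $k\ge1$, and $U_f$ has the homotopy type of a circle.
\item $N=3$, $n=1$, $f$ is locally $1$-unknotted, and $\pi_1(U_f)\cong\ZZ$.
\end{enumerate}
\end{theorem}

Local flatness in the three cases is proved in \cite{BS} (see \cite[Chapter 5]{DV}), \cite{Chapman} and \cite{BW}, respectively. Flatness then follows from \cite{Stallings} and, for $N=3$, from \cite{Papa}.

\begin{theorem}[{\cite{BS}; see \cite[Chapter 5]{DV}}]\label{t:BS}
Suppose $N\ge5$ and $q\ge3$. For each $\eps>0$ there is $\delta>0$ such that every flat embedding $S^n\to S^N$ within $\delta$ of the inclusion extends to a homeomorphism within $\eps$ of the identity.
\end{theorem}

Given $\pi:W\to S^n$, an inclusion $\iota:Y\to W$ is a \emph{$\delta$-equivalence} if there are a map $r:W\to Y$ and homotopies $\iota r\simeq\id$ and $r\iota\simeq\id$ whose tracks have $\pi$-images of diameter less than $\delta$. The next theorem is the case of the controlled $h$-cobordism theorem in which the local fundamental group is $\ZZ$. This group is good, and $\mathrm{Wh}(\ZZ^m)=0$ for all $m$.

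\begin{theorem}[{\cite[Theorem 2.7]{Quinn}; \cite[\S7.2]{FQ} for $n=3$}]\label{t:quinn}
For $n\ge3$ and $\eps>0$ there is $\delta>0$ with the following property. Let $W$ be a compact cobordism from $\partial_0W=S^n\times S^1$ to a closed manifold $\partial_1W$, and let $\pi:W\to S^n$ extend the projection. If both boundary inclusions are $\delta$-equivalences, then $W$ has a product structure whose arcs have $\pi$-images of diameter less than $\eps$.
\end{theorem}

\begin{theorem}\label{t:pi0}
If $N\ne4$, the group $G_0$ is path connected.
\end{theorem}

In the usual notation, this says that $\mathrm{TOP}_{N,n}$ has two components. It follows from \cite{RS} or \cite{Lashof} for $q\ge3$, and from \cite[Theorem B]{KS} for $q=2$. A recent account of these groups is in \cite{ST}.

We say that an embedding $h$ \emph{fixes $\RR^n$} if $h(p)=p$ whenever $p$ or $h(p)$ lies in $\RR^n$.

\begin{theorem}[{\cite[Theorem 5.1 and \S7]{EK}}]\label{t:EK}
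The group $G$ is locally contractible. Moreover, let $C\subset O\subset\RR^N$ with $C$ compact and $O$ open, and let $V$ be a neighborhood of a closed set $Y$. On some neighborhood of the inclusion, in the compact-open topology on embeddings $h:O\to\RR^N$ that fix $\RR^n$, there is a continuous map $h\mapsto\hat h\in G$ such that
\begin{enumerate}
\item $\hat h=h$ on $C$, and $\hat h=\id$ outside $O$;
\item $\hat h=\id$ if $h$ is the inclusion;
\item $\hat h=\id$ on $Y$ if $h=\id$ on $V\cap O$.
\end{enumerate}
\end{theorem}

The cited theorem deforms $h$ to an embedding $h_1$ that is the identity on $C$ and equals $h$ off a compact set. One takes $\hat h=hh_1^{-1}$.

Finally, let $\Phi$ be a continuous sheaf on a manifold $M$ in the sense of \cite[\S2.2]{Gromov}, that is, a sheaf with a notion of continuous family of sections. For compact $C\subset M$, let $\Phi(C)$ denote the germs of sections along $C$. The sheaf is \emph{flexible} if $\Phi(C)\to\Phi(C')$ is a Serre fibration for all compact $C'\subset C$. Let $\Phi^*(M)$ be the space of continuous families $(\varphi_u)_{u\in M}$, where $\varphi_u$ is a germ of a section at $u$.

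\begin{theorem}[{\cite[\S2.2.1]{Gromov}}]\label{t:gromov}
If $\Phi$ is flexible, the natural map $\Phi(M)\to\Phi^*(M)$ is a weak homotopy equivalence. In particular, it induces a bijection on path components.
\end{theorem}

\section{The four main steps and proofs of the main theorems}\label{s:outline}

\subsection{Compact families of flattenings}
The first step turns flatness into uniform flatness. It is proved in \S\ref{s:close}.

\begin{proposition}\label{p:close}
Let $\cF$ be a compact set of flat embeddings $S^n\to S^N$ fixing $\infty$. If $q=2$, assume also that its members are locally $k$-unknotted, with $\delta$ independent of the member, for $k=1$ when $N=3$ and for $1\le k\le N$ when $N\ge5$. Then $\cF$ is uniformly flat.
\end{proposition}

\subsection{Assembling the flattenings}\label{ss:assemble}
In this subsection and in \S\S\ref{s:choice}--\ref{s:scales} we fix $\eta$ and a compact set $\cK\subset\cH$. We let $\cF$ be the set of all $\eta$-quasisymmetric $f:\RR^n\to\RR^N$ such that every $f_z$ is the restriction of a member of $\cK$. Composing with a reflection in the last coordinate where necessary, we may assume that the members of $\cK$ preserve orientation.

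\emph{All constructions are made simultaneously for all $f\in\cF$. In every assertion of relative compactness, $f$ is one of the indices, although the notation omits it.}

Let $X_f$ be the set of orientation-preserving extensions of $f$ in $\cH$. The second step chooses a member of $X_f$ suited to each location and scale, and does so uniformly continuously. It is proved in \S\ref{s:choice}.

\begin{proposition}\label{p:choice}
There are continuous maps $\psi:\HH\to X_f$ such that, for each compact $C\subset\HH$, the maps $w\mapsto\psi(\sigma_zw)_z$, $z\in\HH$, form a relatively compact subset of $C(C,\cH)$.
\end{proposition}

The third step, proved in \S\ref{s:patch}, removes the dependence on location. We call a subset of $\RR^N$ \emph{periodic} if it is invariant under translation by $\ZZ^n$.

\begin{definition}\label{d:system}
Let $O\subset\RR^N$ be open and periodic, and let $P$ be a compact space. A \emph{$P$-system over $O$} consists of maps $F_{j,p}:2^{-j}O\to\RR^N$, for $j\in\ZZ$ and $p\in P$, that agree with $f$ on $\RR^n\cap2^{-j}O$ and have the following property. Each point of $O$ is the center of a ball $D\subset O$ for which the maps
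\[
p\mapsto (F_{j,p})_z|_D,\qquad z=(2^{-j}m,2^{-j}),\quad j\in\ZZ,\quad m\in\ZZ^n,
\]
form a relatively compact subset of $C(P,\Emb(D))$.
\end{definition}

\begin{proposition}\label{p:patch}
For some $\eps>0$ there is a $[0,1]$-system $(F_{j,s})$ over $\{|y|<\eps\}$ such that $F_{j,1}=F_{j+1,0}$ on $\{|y|<\eps2^{-j-1}\}$ for all $j$.
\end{proposition}

The last step, proved in \S\ref{s:scales}, removes the dependence on scale.

\begin{proposition}\label{p:scales}
There are homeomorphisms $E:\RR^N\setminus\RR^n\to U_f$ such that the maps
\[
v\mapsto\tau_z^{-1}E(p+|y|v),\qquad p=(x,y)\in\RR^N\setminus\RR^n,\quad z=(x,|y|),
\]
form a relatively compact subset of $\Emb(B(0,1/10))$.
\end{proposition}

\subsection{Proofs of the theorems and corollaries}

\begin{proof}[Proof of Theorem \ref{t:flat}]
If $F$ is a quasiconformal extension of $f$, the maps $F_z$ are uniformly quasiconformal, fix $0$, and satisfy $|F_z(e_1)|\in[1/\eta(1),1]$. They are therefore relatively compact in $\cH$.

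Conversely, suppose $f\in\cF$, and let $E$ be given by Proposition \ref{p:scales}. For $p=(x,y)$ and $z=(x,|y|)$, compactness gives $|E(p)-f(x)|\le C\rho(z)$. It also shows that $E(B(p,|y|/10))$, which is contained in $U_f$, contains $B(E(p),\rho(z)/C)$. Hence
\begin{equation}\label{e:dist}
\rho(z)/C\le\dist(E(p),\Sigma_f)\le|E(p)-f(x)|\le C\rho(z).
\end{equation}
The maps in Proposition \ref{p:scales} and their inverses are equicontinuous. Together with \eqref{e:dist}, this shows that $E$ is solid, with moduli independent of $f$.

Let $F$ be the approximation to $E$ given by Theorem \ref{t:solid}. It satisfies \eqref{e:dist} with a larger constant. Consequently $F$ satisfies \eqref{e:deriv} and is quasiconformal off $\RR^n$. Also by \eqref{e:dist}, setting $F=f$ on $\RR^n$ gives a continuous bijection of $\RR^N$, which is a homeomorphism. The set $\RR^n$ is removable \cite[Theorem 35.1]{Vaisala}, so $F$ is quasiconformal on $\RR^N$, with dilatation controlled by the constant in \eqref{e:deriv}.
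\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Necessity.} We first consider $\Sigma=\RR^n$. Let $\gamma:S^k\to\RR^N\setminus\RR^n$ be admissible, with $k=1$ or $q=2$. Put $d=\diam|\gamma|$ and fix $(x_0,y_0)\in|\gamma|$. If $|y|>2d$ at some point of $|\gamma|$, cone $\gamma$ to that point. Otherwise, deform $\gamma$ by $(x,y)\mapsto(x,y+sy/|y|)$ for $0\le s\le d$. The result lies in $\{|x-x_0|\le d,\ d\le|y|\le3d\}$, which is homotopy equivalent to $S^{q-1}$, and it contracts there. In both cases \eqref{e:uniform} holds with $c=7$. Each inequality in \eqref{e:uniform} is preserved, with a new constant, by quasisymmetric homeomorphisms of $\RR^N$. This proves necessity.

\emph{Sufficiency.} Let $\cF_0$ be the set of normalized $\eta$-quasisymmetric embeddings satisfying the hypothesis with constant $c$. It contains every $f_z$, and its closure $\overline{\cF_0}$ is compact. By Theorem \ref{t:flat} it is enough to show that $\overline{\cF_0}$ is uniformly flat.

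Suppose $g_i\in\cF_0$ and $g_i\to g$. An admissible map $\gamma$ into $U_g$ is, for large $i$, an admissible map into $U_{g_i}$. Let $\bar\gamma_i$ be an extension satisfying \eqref{e:uniform} for $\Sigma_{g_i}$. The sets $|\bar\gamma_i|$ lie in a fixed ball, and
\[
\dist(|\gamma|,\Sigma_{g_i})\le(1+c)\dist(p,\Sigma_{g_i})\quad\text{for }p\in|\bar\gamma_i|.
\]
The left side is bounded below, and $\dist(\cdot,\Sigma_{g_i})\to\dist(\cdot,\Sigma_g)$ locally uniformly. So for large $i$ the map $\bar\gamma_i$ satisfies \eqref{e:uniform} for $\Sigma_g$ with constant $2c$. Thus all $g\in\overline{\cF_0}$ satisfy the hypothesis with constant $2c$.

Next let $\gamma$ be admissible and of small chordal diameter, and let $R$ be large. If $|\gamma|$ misses $B(0,R)$, the second inequality in \eqref{e:uniform} and the fact that $0\in\Sigma_g$ show that $|\bar\gamma|$ misses $B(0,R/(1+2c))$. Otherwise $|\gamma|$ has small Euclidean diameter, and so does $|\bar\gamma|$. Hence the members of $\overline{\cF_0}$ are locally $k$-unknotted for the relevant $k$, with a common $\delta$. If $q=2$, the hypothesis also gives $\pi_1(U_g)=H_1(U_g)=\ZZ$. If moreover $N\ge5$, it gives $\pi_k(U_g)=0$ for $k\ge2$, so that $U_g\simeq S^1$. By Theorem \ref{t:topflat} every $g\in\overline{\cF_0}$ is flat, and Proposition \ref{p:close} applies.

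If $f$ is bi-Lipschitz, then $\rho(x,r)$ is comparable to $r$. By \eqref{e:deriv}, the quasiconformal maps $F$ and $F^{-1}$ have bounded derivatives, so both are Lipschitz.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curves}]
A properly embedded line in $\RR^N$ has bounded turning if and only if it is a quasisymmetric image of $\RR$. This is \cite[Theorem 4.9]{TV80}, applied to an exhaustion by arcs. Now use Theorem \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:stable}]
Regard the normalized $\eta$-quasisymmetric embeddings $g:S^n\to S^N$ as a compact set of embeddings into $S^{N+1}$, of codimension at least three. Let $B$ be a small open ball of $S^{N+1}$ centered on $\Sigma_g$. The set $B\setminus\Sigma_g$ is the union of two contractible halves, which meet in $(B\cap S^N)\setminus\Sigma_g$. This intersection is connected because $n\le N-2$. By van Kampen's theorem $B\setminus\Sigma_g$ is simply connected. Apply Theorem \ref{t:topflat}(1), Proposition \ref{p:close} and Theorem \ref{t:flat} in dimension $N+1$.
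\end{proof}

\begin{proof}[Proof of Corollary \ref{c:klein}]
After M\"obius changes of coordinates, $\Lambda=\Sigma_f$ for a quasisymmetric $f:\RR^n\to\RR^N$ \cite{QM}. Let $F\in\cH$ extend $f$. The group acts cocompactly on distinct triples in $\Lambda$. For $z=(a,r)$, choose a group element $\gamma_z$ that takes the triple $(f(a),f(a+re_1),\infty)$ into a fixed compact set of such triples. The M\"obius maps $\mu_z=\tau_z^{-1}\gamma_z^{-1}$ are then relatively compact, and $\Sigma_{f_z}=\mu_z\Lambda$. Hence the maps $\phi_z=f^{-1}\mu_z^{-1}f_z$ form a relatively compact set of homeomorphisms of $S^n$. Extend them to $S^N$ by taking joins. The maps $\mu_zF\phi_z$ extend the $f_z$ and are relatively compact in $\cH$, so Theorem \ref{t:flat} applies.
\end{proof}

\section{Flattening nearby spheres}\label{s:close}

In this section we prove Proposition \ref{p:close}. For a map $h$ between subsets of $\RR^n\times Y$ or $S^n\times Y$, the \emph{displacement} of $h$ is the supremum of the distance from $\pi(p)$ to $\pi(h(p))$, where $\pi$ is the first projection. The first lemma is a version of the wrapping trick of Edwards and Siebenmann; compare \cite{Siebenmann}.

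\begin{lemma}\label{l:wrap}
There is $C=C(n)$ with the following property. If $h:(-10,10)^n\times S^1\to\RR^n\times S^1$ is an embedding of displacement at most $\delta\le1/C$, then some homeomorphism of $\RR^n\times S^1$ of displacement at most $C\delta$ agrees with $h$ on $[-1,1]^n\times S^1$.
\end{lemma}

\begin{proof}
We enlarge the domain one coordinate at a time. Suppose $h$ is defined on $I_1\times\dots\times I_n\times S^1$, where each $I_m$ is an open interval containing $[-9,9]$, possibly all of $\RR$. By invariance of domain and connectedness, its image contains the corresponding set with each bounded interval shortened by $2\delta$ at both ends. The compositions below are defined after the bounded intervals, other than the one being treated, have been shortened by $O(\delta)$.

Let $t$ be the coordinate to be treated. Let $\lambda$ be the translation $t\mapsto t+1$, and let $\lambda_0$ be a fixed piecewise linear homeomorphism in $t$, supported in $[-6,6]$ and equal to $\lambda$ on $[-3,3]$. Extend $h\lambda_0h^{-1}$ by the identity and put
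\[
T=(h\lambda_0h^{-1})\lambda_0^{-1}\lambda.
\]
Then $\pi T$ is within $O(\delta)$ of $\pi\lambda$. Also $T=\lambda$ where $|t|\ge8$, and $Th=h\lambda$ where $|t|\le2$. By the last identity, the maps $T^lh\lambda^{-l}$ on $\{|t-l|<2\}$, $l\in\ZZ$, agree on overlaps. They define an open map $h'$ for all $t\in\RR$, equal to $h$ where $|t|<2$. An orbit of $T$ meets $\{|t|<9\}$ a bounded number of times, so $h'$ has displacement $O(\delta)$. Two points with the same image therefore lie in a common set $\{|t-l|<2\}$, on which $h'$ is injective. Thus $h'$ is an embedding.

After $n$ steps we have an open embedding of $\RR^n\times S^1$ with displacement $O(\delta)$. It is proper, hence onto.
\end{proof}

\begin{lemma}\label{l:cone}
For each $\eps>0$ there is $\delta>0$ such that every homeomorphism $h$ of $S^n\times S^1$ of displacement less than $\delta$ extends to a homeomorphism of $S^n\times B^2$ that has displacement at most $\eps$ and is the identity on $S^n\times\{0\}$.
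\end{lemma}

\begin{proof}
Choose a cube $Q=[-R,R]^n$, $R\ge1$, such that $S^n\setminus\frac12Q$ has chordal diameter less than $\eps$. If $\delta$ is small, Lemma \ref{l:wrap}, rescaled, gives a homeomorphism $\hat h$ of $\RR^n\times S^1$ that equals $h$ over $Q$ and has Euclidean displacement at most $\min\{\eps,1\}/4$.

Let $\lambda_s$, $0<s\le1$, be an isotopy of $\RR^n$ with $\lambda_1=\id$ and $\lambda_s(s^{-2}Q)\subset Q$, whose supports are bounded locally uniformly in $s$. Let $d_s(x)=sx$. These maps act on $S^n\times S^1$ through the first factor. Define
\[
h_s=d_s\,(\hat h\lambda_s^{-1}\hat h^{-1})\,h\,\lambda_s\,d_s^{-1}.
\]
The map in parentheses has compact support in $\RR^n\times S^1$. Hence $h_s$ is an isotopy of $S^n\times S^1$, with $h_1=h$. Over $s^{-1}Q$ we have $h_s=d_s\hat hd_s^{-1}$, whose Euclidean displacement is at most $s\min\{\eps,1\}/4$. It follows that $h_s$ maps points lying over the complement of $s^{-1}Q$ to points lying over the complement of $\frac12s^{-1}Q$. So the chordal displacement of $h_s$ is at most $\eps$ and tends to $0$ with $s$. Use $h_s$ on $S^n\times\{|w|=s\}$ and the identity on $S^n\times\{0\}$.
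\end{proof}

Suppose now that $q=2$. For a flat embedding $g$, Alexander duality gives $H_1(U_g)=\ZZ$. Let $\ell:U_g\to S^1$ be a map inducing an isomorphism on $H_1$.

\begin{lemma}\label{l:homotopy}
Consider a set of flat embeddings that are locally $k$-unknotted for $1\le k\le m$, with common $\delta$. For each $\eps>0$ there is $\delta'>0$ such that the following holds for every $g$ in the set. Let $Y$ be a compact polyhedron of dimension at most $m$. Let $u,v:Y\to U_g$ be $\delta'$-close maps into the $\delta'$-neighborhood of $\Sigma_g$, with $\ell u\simeq\ell v$. Then $u$ and $v$ are homotopic in $U_g$ with tracks of diameter less than $\eps$.
\end{lemma}

\begin{proof}
Triangulate $Y$ so that simplices have images of diameter less than $\delta'$ under $u$ and $v$. Fix a homotopy $L$ from $\ell u$ to $\ell v$. For a vertex $a$, let $B$ be the open ball of radius $2\delta'$ about $u(a)$. The set $B\setminus\Sigma_g$ is connected, and by flatness it contains a loop on which $\ell$ has degree one. We can therefore join $u(a)$ to $v(a)$ in $B\setminus\Sigma_g$ by a path whose image under $\ell$ is homotopic, with fixed endpoints, to $L(a,\cdot)$. For each edge $e$, the resulting loop on $\partial(e\times[0,1])$ has degree zero under $\ell$, so it is admissible. Fill in the cells $e\times[0,1]$ in order of increasing dimension, using local unknottedness $m$ times.
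\end{proof}

\begin{proof}[Proof of Proposition \ref{p:close}]
The set $\{F\in\cH:F|_{S^n}\in\cF\}$ is closed in $\cH$, and restriction maps it continuously onto $\cF$. If this map is open, then some compact subset maps onto $\cF$ \cite[IX, \S2, Proposition 18]{Bourbaki}, as required. So let $f_i\to f$ in $\cF$ and let $F\in\cH$ extend $f$. We must find extensions of the $f_i$ that converge to $F$. Composing with $F^{-1}$ preserves the hypotheses, so we may assume that $f$ is the inclusion and $F=\id$. If $q\ge3$, we are done by Theorem \ref{t:BS}.

Suppose $q=2$. Give the complement in $S^N$ of the circle orthogonal to $S^n$ its usual coordinates $(x,w)\in S^n\times\RR^2$. Put $\pi(x,w)=x$ and $V_a=\{|w|\le a\}$. The angle $\theta=w/|w|$ extends to a map $S^N\setminus S^n\to S^1$. We shall choose $a$ small, then $i$ large, then $b<a$ small. A quantity is called \emph{small} if it can be made arbitrarily small by such choices.

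Write $g=f_i$ and let $\Psi$ be any homeomorphism extending $g$. We may assume that $\Psi(V_b)\subset\inte V_a$ and that $\Psi$ moves points of $V_b$ a small distance. Put
\[
W=V_a\setminus\Psi(\inte V_b),\qquad\partial_0W=\partial V_a,\qquad\partial_1W=\Psi(\partial V_b),\qquad\ell=\theta\Psi^{-1}.
\]
Radial projection outside $V_a$, together with radial projection in the coordinates $\Psi$ inside $\Psi(V_b)$, gives a retraction $\varrho:V_1\setminus\Sigma_g\to W$ that changes $\pi$ by a small amount. The inclusion $\Sigma_g\subset V_a$ is an isomorphism on $H_n$. By Alexander duality, after composing $\Psi$ with a reflection if necessary, $\ell$ is homotopic to $\theta$ on $S^N\setminus\inte V_a$. Hence $\ell$ is homotopic on $U_g$ to a map $\ell_0$ that equals $\theta$ on $\partial V_a$.

\emph{Case 1: $N\ge5$.} On $V_{2a}\setminus\Sigma_g$ define
\[
r_0(p)=(\pi(p),a\ell_0(p))\in\partial_0W,\qquad r_1(p)=\Psi(\pi(p),b\ell(p))\in\partial_1W.
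\]
Both maps move points a small distance, and $\ell_0r_0=\ell_0$ and $\ell r_1=\ell$. Apply Lemma \ref{l:homotopy} on a compact polyhedral neighborhood of $W$ in $V_{2a}\setminus\Sigma_g$, and then apply $\varrho$. This shows that $r_0$ and $r_1$ are homotopic in $W$ to the identity, with tracks of small $\pi$-diameter. On $\partial_0W$, the map $r_0$ is the identity. On $\partial_1W$, in the coordinates $\Psi$, the map $r_1$ preserves the angle and moves $x$ a small distance. It is thus homotopic to the identity along short geodesics. So both boundary inclusions are $\delta$-equivalences with $\delta$ small.

By Theorem \ref{t:quinn}, $W$ is a product whose arcs have small $\pi$-diameter. Use this product structure to extend $\Psi|_{V_b}$ to a homeomorphism $\Psi_1$ of $V_a$ of small displacement. By Lemma \ref{l:cone}, $\Psi_1|_{\partial V_a}$ extends to a homeomorphism $\Psi_2$ of $V_a$ that has small displacement and is the identity on $S^n$. Then $\Psi_1\Psi_2^{-1}$, extended by the identity outside $V_a$, extends $g$ and moves all points a small distance.

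\emph{Case 2: $N=3$.} Before choosing $a$, fix $\eps>0$ and cyclically ordered points $x_1,\dots,x_m\in S^1$ with gaps less than $\eps$. Fix open arcs $I_j\ni x_j$ with disjoint closures. The circles
\[
\gamma_j=\{x_j\}\times\{|w|=a\}\quad\text{and}\quad\gamma_j'=\Psi(\{x_j\}\times\{|w|=b\})
\]
are close together, and $\ell$ has degree one on each. By Lemma \ref{l:homotopy} with $m=1$, followed by $\varrho$, they bound a singular annulus in the $3$-manifold $W\cap\pi^{-1}(I_j)$. Neither bounds a disc there. By the extension of Dehn's lemma in \cite{SW}, they bound a properly embedded tame annulus in this manifold. Adding the disc $\Psi(\{x_j\}\times\{|w|\le b\})$ gives a meridian disc $\Delta_j\subset\pi^{-1}(I_j)$ of the solid torus $V_a$. Its boundary is $\gamma_j$, and it meets $\Sigma_g$ only at $g(x_j)$, transversally.

The discs $\Delta_j$ cut $V_a$ into $3$-balls of diameter $O(\eps+a)$. The ball between $\Delta_j$ and $\Delta_{j+1}$ meets $\Sigma_g$ in the arc $g([x_j,x_{j+1}])$. This ball--arc pair is a connected summand of the trivial knot $\Sigma_g$, so it is trivial. Map each disc $\{x_j\}\times\{|w|\le a\}$ homeomorphically onto $\Delta_j$, fixing its boundary and sending its center to $g(x_j)$. Together with the identity on $\partial V_a$, these maps extend over the trivial pairs, and the extensions can be chosen to equal $g$ on the arcs. With the identity outside $V_a$, we obtain an extension of $g$ that moves points by $O(\eps+a)$.
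\end{proof}

\section{Assembling flattenings I: a uniformly continuous choice}\label{s:choice}

In this section we prove Proposition \ref{p:choice}. Let $\cD_j$ be the cubical complex on $\RR^n$ with vertex set $2^{-j}\ZZ^n$. Give $\HH$ the regular cell structure whose cells are
\[
Q\times\{2^{-j}\}\quad\text{and}\quad Q\times[2^{-j-1},2^{-j}],\qquad j\in\ZZ,\quad Q\in\cD_j.
\]
For such a cell $e$, let $z(e)=(a,2^{-j})$, where $a$ is the lowest vertex of $Q$. The \emph{model} $e^*=\sigma_{z(e)}^{-1}e$ is one of finitely many cells.

\begin{lemma}\label{l:cohom}
Let $m\ge2$ and let $Z$ be a finite subset of an abelian group $\Pi$. There is a finite set $Z'\subset\Pi$ such that every cellular $m$-cocycle on $\HH$ with values in $Z$ is the coboundary of a cochain with values in $Z'$.
\end{lemma}

\begin{proof}
We may assume that $\Pi$ is finitely generated, and then that it is cyclic. If it is finite, the claim holds because $\HH$ is contractible. So let $\Pi=\ZZ$. We write $d$ for the coboundary, and we first find a bounded real primitive.

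Let $R:C^*(\cD_{j+1})\to C^*(\cD_j)$ add the values over the subdivision of each cell. There are a cochain map $P:C^*(\cD_j)\to C^*(\cD_{j+1})$ and an operator $h$ of degree $-1$, bounded in the supremum norm, with
\begin{equation}\label{e:operators}
RP=1,\qquad Rh=0,\qquad 1-PR=dh+hd,\qquad\|P\|\le2^{-k}\text{ in degree }k.
\end{equation}
For $n=1$, let $P$ interpolate $0$-cochains linearly and divide the value of a $1$-cochain equally between the two halves of an edge. If $u$ has the values $u',u''$ on the left and right halves of an edge, let $hu$ be $(u'-u'')/2$ at the midpoint and $0$ at the endpoints. For general $n$, use $P^{\otimes n}$ and $\sum_i(PR)^{\otimes(i-1)}\otimes h\otimes1^{\otimes(n-i)}$, with the usual signs.

An $m$-cochain on $\HH$ is a pair of sequences $u_j\in C^m(\cD_j)$ and $v_j\in C^{m-1}(\cD_j)$. Its coboundary is $(du_j,\ Ru_{j+1}-u_j-dv_j)$. Suppose $(u,v)$ is a bounded cocycle. Since $\|P\|\le1/2$ in degree $m-1$, the recurrence
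\[
b_{j+1}=P(b_j+v_j)+hu_{j+1},\qquad j\in\ZZ,
\]
has a solution bounded by a constant times the norm of $(u,v)$. By \eqref{e:operators}, $Rb_{j+1}-b_j=v_j$. By \eqref{e:operators} and the cocycle condition, the bounded sequence $e_j=db_j-u_j$ satisfies $e_{j+1}=Pe_j$, so it vanishes. Thus $\beta=(b,0)$ is a bounded real primitive.

Let $\beta_0$ be any integer primitive. Since $m-1\ge1$ and $\HH$ is contractible, $\beta_0-\beta=d\xi$ for a real cochain $\xi$. Then $\beta_0-d\lfloor\xi\rfloor=\beta+d(\xi-\lfloor\xi\rfloor)$ is a bounded integer primitive.
\end{proof}

\begin{lemma}\label{l:spheres}
A relatively compact set $\mathcal A\subset C(S^k,G_0)$ meets finitely many homotopy classes. If its members are null-homotopic, they have extensions forming a relatively compact subset of $C(B^{k+1},G_0)$.
\end{lemma}

\begin{proof}
By Theorem \ref{t:EK} there are a closed neighborhood $V$ of the identity in $G_0$ and a homotopy $\Lambda_s:V\to G_0$ from the inclusion to the constant map $\id$. Choose $\alpha_1,\dots,\alpha_m\in\mathcal A$ so that for each $\alpha\in\mathcal A$ some pointwise product $\alpha_i^{-1}\alpha$ has values in $V$. The homotopies $\alpha_i\Lambda_s(\alpha_i^{-1}\alpha)$ from $\alpha$ to $\alpha_i$ form a relatively compact set. For the second assertion, follow them by fixed null-homotopies of the $\alpha_i$.
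\end{proof}

\begin{proof}[Proof of Proposition \ref{p:choice}]
Call a map $\psi$ from a skeleton of $\HH$ to $X_f$ \emph{controlled} if, for each model cell, the maps
\[
e^*\to\cH,\qquad w\mapsto\psi(\sigma_{z(e)}w)_{z(e)},
\]
form a relatively compact set as $e$ ranges over the cells of the skeleton with that model. By \eqref{e:basepoint} and the Arzel\`a--Ascoli theorem, it suffices to find a controlled map on all of $\HH$.

For each cell $e$, choose $\kappa_e\in\cK$ extending $f_{z(e)}$, and define a homeomorphism
\[
\Theta_e:G_0\to X_f,\qquad\Theta_e(g)=\tau_{z(e)}\kappa_e\,g\,\sigma_{z(e)}^{-1}.
\]
It has the form $g\mapsto F\sigma_zg\sigma_z^{-1}$ with $F\in X_f$ and $z\in\HH$. Since $X_f$ and $\HH$ are path connected (Theorem \ref{t:pi0}), all the $\Theta_e$ are homotopic. They therefore give a single identification of $\pi_k(X_f)$ with $\pi_k(G_0)$. Base points can be ignored, as $G_0$ is a path connected group.

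On vertices, put $\psi(e)=\Theta_e(\id)$. Suppose that $\psi$ is controlled on the $k$-skeleton. For each $(k+1)$-cell $e$, let
\[
\alpha_e=\Theta_e^{-1}\circ\psi\circ\sigma_{z(e)}:\partial e^*\to G_0.
\]
By \eqref{e:basepoint}, these maps form a relatively compact set for each model. If all of them are null-homotopic, Lemma \ref{l:spheres} gives a controlled extension to the $(k+1)$-skeleton. This is the case when $k=0$.

For $k\ge1$, the classes $[\alpha_e]\in\pi_k(G_0)$ make up the obstruction cocycle of $\psi$. By Lemma \ref{l:spheres} it takes values in a finite set independent of $f$. By Lemma \ref{l:cohom} it is the coboundary of a $k$-cochain $\beta$ with values in another such set. For each model $k$-cell and each of these finitely many values, fix a map of the cell to $G_0$ that is $\id$ on the boundary and represents the negative of the value. On each $k$-cell $e$, multiply $\Theta_e^{-1}\psi\sigma_{z(e)}$ pointwise by the map chosen for $\beta(e)$. The new map $\psi$ is still controlled, and its obstruction cocycle is zero. This completes the induction.
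\end{proof}

\section{Assembling flattenings II: patching along the plane}\label{s:patch}

In this section we prove Proposition \ref{p:patch}. Let $A\subset\RR^n$ be closed and periodic, and let $A^\eps$ be its closed $\eps$-neighborhood in $\RR^N$. Consider a collection of families of embeddings of $A^\eps$, or of $\RR^N$, each family parameterized by a compact space $P$. We call the collection \emph{bounded} if, for each compact subset $D$ of the domain, the conjugates of the families by integer translations restrict to a relatively compact subset of $C(P,\Emb(D))$.

\begin{lemma}\label{l:system}
Let $F$ be a $P$-system over a neighborhood of $A$. For all small $\eps>0$, each $F_{j,p}$ embeds $2^{-j}A^\eps$. Moreover, there are $0<\delta(\eps)\le\Delta(\eps)$, with $\Delta(\eps)\to0$ as $\eps\to0$, such that
\begin{equation}\label{e:balls}
B(f(x),\delta\rho(x,2^{-j}))\subset F_{j,p}(B(x,\eps2^{-j}))\subset B(f(x),\Delta\rho(x,2^{-j}))
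\end{equation}
for all $x\in2^{-j}A$. If $F'$ is a second such system, then the maps $v\mapsto2^jF_{j,p}^{-1}F'_{j,p}(2^{-j}v)$ are defined on some $A^{\eps'}$, fix $\RR^n$, and form a bounded collection.
\end{lemma}

\begin{proof}
Since $A/\ZZ^n$ is compact, \eqref{e:balls} follows from Definition \ref{d:system} and \eqref{e:basepoint}. Suppose points of $B(x,\eps2^{-j})$ and $B(x',\eps2^{-j})$ have the same image. Then
\[
|f(x)-f(x')|\le\Delta\bigl(\rho(x,2^{-j})+\rho(x',2^{-j})\bigr).
\]
By \eqref{e:rho}, $2^j|x-x'|$ is small if $\eps$ is small. Both points then lie in one of the rescaled balls of Definition \ref{d:system}, so they coincide. The same argument applies to limits of the rescaled maps. For the last assertion, use \eqref{e:balls} to choose $\eps'$ with $F'_{j,p}(B(x,\eps'2^{-j}))\subset F_{j,p}(B(x,\eps2^{-j}))$, and use the continuity of inversion and composition.
\end{proof}

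Next we need a uniform version of the isotopy extension theorem.

\begin{lemma}\label{l:isotopy}
Let $0<\eps<1/2$. Suppose given a bounded collection of families $g_{p,s}:A^\eps\to\RR^N$, $(p,s)\in P\times[0,1]$, of embeddings that fix $\RR^n$, with each $g_{p,0}$ the inclusion. Then there are $\delta>0$ and a bounded collection of families $\hat g_{p,s}\in G$, supported in $A^\eps$, with $\hat g_{p,0}=\id$ and $\hat g_{p,s}=g_{p,s}$ on $A^\delta$.
\end{lemma}

\begin{proof}
Color the unit cubes of $\RR^n$ by the residues modulo $3$ of their coordinates. We treat the $3^n$ colors in turn. Let $A_0$ be the part of $A$ in cubes of the colors already treated, and assume that all $g_{p,s}$ are the identity on a fixed neighborhood $A_0^{\delta_0}$. Let $Q$ be a cube of the next color. After translating by an element of $3\ZZ^n$, we may suppose that $Q$ is a fixed cube; this does not change $A$ or $A_0$.

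Choose a bounded open neighborhood $O\subset A^\eps$ of $A\cap Q$, within distance $\eps$ of $Q$, whose closure lies in the interior of $g_{p,s}(A^\eps)$ for all members of the collection. Choose a compact neighborhood $C\subset O$ of $A\cap Q$. Apply Theorem \ref{t:EK} with $Y=A_0^{\delta_0/2}$ and $V=A_0^{\delta_0}$. By boundedness, there is a partition $0=s_0<\dots<s_m=1$ such that all the maps $h_{p,s}=g_{p,s}g_{p,s_i}^{-1}|_O$, $s\in[s_i,s_{i+1}]$, lie in a compact subset of the domain of the operator $h\mapsto\hat h$. Define inductively
\[
g^Q_{p,0}=\id,\qquad g^Q_{p,s}=\hat h_{p,s}\circ g^Q_{p,s_i}\quad\text{for }s\in[s_i,s_{i+1}].
\]
These homeomorphisms are supported in $O$ and are the identity on $A_0^{\delta_0/2}$. They agree with $g_{p,s}$ at every point whose track under $g$ stays in $C$. By equicontinuity, such points fill a fixed neighborhood of $A\cap Q$.

Cubes of the same color give disjoint supports. Let $g'_{p,s}$ be the product of the $g^Q_{p,s}$ over these cubes; this is a bounded collection. Replace $g_{p,s}$ by $(g'_{p,s})^{-1}g_{p,s}$. The new maps are the identity on a fixed neighborhood of the enlarged set $A_0$, and we pass to the next color. The composition of the $3^n$ maps $g'_{p,s}$ is the required $\hat g_{p,s}$.
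\end{proof}

\begin{proof}[Proof of Proposition \ref{p:patch}]
Periodic open subsets of $\RR^N$ correspond to open subsets of $\TT^n\times\RR^q$, where $\TT^n=\RR^n/\ZZ^n$. Definition \ref{d:system} is local on this manifold. It therefore defines a continuous sheaf, whose continuous families with compact parameter space $P$ are the $P$-systems. Let $\Phi$ be its restriction to $\TT^n\times\{0\}$. For compact $C\subset\TT^n$ with preimage $A\subset\RR^n$, a map $P\to\Phi(C)$ is represented by a $P$-system over a periodic neighborhood of $A$.

We claim that $\Phi$ is flexible. Let $A'\subset A$ be closed periodic sets. Let $F$ be a $P$-system near $A$, and let $F'$ be a $P\times[0,1]$-system near $A'$ with $F'_{j,p,0}=F_{j,p}$. By Lemma \ref{l:system}, the maps $F_{j,p}^{-1}F'_{j,p,s}$, rescaled by $2^j$, satisfy the hypotheses of Lemma \ref{l:isotopy} near $A'$. Let $\hat g_{j,p,s}$ be the resulting isotopies, scaled back. They fix $\RR^n$, and their rescalings are uniformly equicontinuous. Hence $F_{j,p}\hat g_{j,p,s}$ is a $P\times[0,1]$-system near $A$. It starts at $F$ and agrees with $F'$ near $A'$. This proves the claim.

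Let $\psi$ be given by Proposition \ref{p:choice}. For $s\in[0,1]$ and $u\in\TT^n$, define a germ $\varphi^s_u$ of a section of $\Phi$ at $u$ as follows. Its $j$th member, near each point $a\in2^{-j}(u+\ZZ^n)$, is the map $\psi(a,2^{-j-s})$. Proposition \ref{p:choice} says that $s\mapsto\varphi^s$ is a path in $\Phi^*(\TT^n)$.

The shift $(\mathsf SF)_j=F_{j+1}$ takes systems over $O$ to systems over $\frac12O$, by \eqref{e:basepoint}. It acts continuously on $\Phi(\TT^n)$. It also acts on $\Phi^*(\TT^n)$, by letting $(\mathsf S\varphi)_u$ be the germ of $\mathsf S\varphi_{2u}$ at $u$. These actions commute with the natural map $\Phi(\TT^n)\to\Phi^*(\TT^n)$, and $\mathsf S\varphi^0=\varphi^1$.

By Theorem \ref{t:gromov}, some $F\in\Phi(\TT^n)$ is joined to $\varphi^0$ by a path in $\Phi^*(\TT^n)$. Then $\mathsf SF$ is joined to $\varphi^1$, hence to $\varphi^0$, hence to $F$. By Theorem \ref{t:gromov} again, $F$ and $\mathsf SF$ are joined by a path in $\Phi(\TT^n)$. Such a path is the required system.
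\end{proof}

\section{Assembling flattenings III: patching across scales}\label{s:scales}

It remains to prove Proposition \ref{p:scales}. Put
\[
\cT_j=\{|y|\le2^{-j}\},\qquad\Omega_j=\bigcup_{x\in\RR^n}B(f(x),\rho(x,2^{-j})).
\]
The sets $\Omega_j$ decrease as $j$ increases, and their union is $\RR^N$. By \eqref{e:rho}, if a fixed point belongs to $B(f(x),\rho(x,2^{-j}))$ with $j\ge0$, then $x$ lies in a bounded set independent of $j$. It follows that $\bigcap_j\Omega_j=f(\RR^n)$. In this section a sequence of maps indexed by $j$ is called \emph{bounded} if its conjugates by the dilations $2^j$ form a bounded collection.

\begin{proof}[Proof of Proposition \ref{p:scales}]
Take the system of Proposition \ref{p:patch} and write $F_j=F_{j,0}$. After shifting $j$ by a constant, we may assume by Lemma \ref{l:system} that $F_j$ embeds $\cT_{j-1}$. By \eqref{e:balls} and \eqref{e:rho}, there is an integer $a\ge1$ such that, for all $x\in\RR^n$ and all $j$,
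\begin{equation}\label{e:nested}
\begin{aligned}
B(f(x),\rho(x,2^{-j-a}))&\subset F_j(B(x,2^{-j-2})),\\
F_j(B(x,2^{1-j}))&\subset B(f(x),\rho(x,2^{a-j})).
\end{aligned}
\end{equation}
In particular, $\Omega_{j+a}\subset F_j(\cT_j)\subset\Omega_{j-a}$. Put $m=2a$. By \eqref{e:nested}, the maps
\[
u_j=F_j^{-1}F_{j+m}:\cT_{j+m-1}\to\cT_{j+2}
\]
are well defined. They are proper embeddings that fix $\RR^n$, and they form a bounded sequence.

Concatenate $m$ consecutive paths from Proposition \ref{p:patch} and compose with $F_j^{-1}$. By Lemma \ref{l:system}, this gives a bounded sequence of isotopies from the inclusion to $u_j$, defined on tubes of radius comparable to $2^{-j}$. Apply Lemma \ref{l:isotopy} with $A=\RR^n$. We obtain an integer $b\ge0$ and a bounded sequence $g_j\in G$, supported in $\cT_{j+1}$, with
\[
g_j=u_j\quad\text{on }\cT_{j+m+b}.
\]

We have no control of $b$ in terms of $m$, so we enlarge the tube on which this identity holds. Fix a homeomorphism $r_0\in G$ that acts radially in $y$, is supported in $\inte\cT_{m-1}$, and takes $\cT_{m+b}$ onto $\cT_m$. Put $r_j(p)=2^{-j}r_0(2^jp)$. Extend $u_jr_ju_j^{-1}$ by the identity and define
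\[
h_j=(u_jr_ju_j^{-1})\,g_j\,r_j^{-1}.
\]
This is a bounded sequence in $G$, and $h_j$ is supported in $\cT_{j+1}$. Since $r_j^{-1}$ maps $\cT_{j+m}$ onto $\cT_{j+m+b}$, we have $h_j=u_j$ on $\cT_{j+m}$. Hence $E_j=F_jh_j$ is a homeomorphism of $\cT_j$ onto $F_j(\cT_j)$ with
\begin{equation}\label{e:match}
E_j=F_j\ \text{ on }\cT_j\setminus\cT_{j+1},\qquad E_j=F_{j+m}\ \text{ on }\cT_{j+m}.
\end{equation}

Define $E=E_j$ on $\cT_j\setminus\cT_{j+m}$ for $j\in m\ZZ$. By \eqref{e:match}, $E$ maps this shell bijectively onto $F_j(\cT_j)\setminus F_{j+m}(\cT_{j+m})$. The nested sets $F_j(\cT_j)$ have union $\RR^N$ and intersection $f(\RR^n)$. So $E$ is a bijection of $\RR^N\setminus\RR^n$ onto $U_f$.

Again by \eqref{e:match}, $E=E_j$ on the larger shell $\cT_j\setminus\cT_{j+m+1}$. Given $p=(x,y)$ with $y\neq0$, choose $j\in m\ZZ$ with $\frac342^{-j-m}<|y|\le\frac342^{-j}$. The ball $B(p,|y|/10)$ lies in the larger shell, so $E=F_jh_j$ on it. Thus $E$ is a homeomorphism. The relative compactness asserted in the proposition follows from Definition \ref{d:system}, the boundedness of the sequence $h_j$, and \eqref{e:basepoint}.
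\end{proof}

\end{document}
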